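\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\dz}{\partial_z}
\newcommand{\db}{\partial_{\overline z}}
\newcommand{\G}{\widetilde\Gamma}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Gauge uniqueness by Cauchy data on arbitrary subboundary for elliptic systems with critical coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$-systems $\Delta+2A\dz+2B\db+Q$ in a bounded plane domain, with $A,B\in L^2$ and $Q\in L^s$, $s>1$. Two such systems have the same Cauchy data on an open part of the boundary if and only if they are gauge equivalent. The statement fails for $A\in L^p$ with $p<2$, and for $s=1$. The data also determine the domain and, more generally, an unknown Riemannian surface up to a conformal diffeomorphism.
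\end{abstract}

\section{Introduction}

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain, not necessarily simply connected, with outer unit normal $\nu$. Let $\G\subset\partial\Omega$ be open and nonempty, and put $\Gamma_0=\partial\Omega\setminus\G$. We write $z=x_1+ix_2$, fix $s\in(1,2)$, and consider
\begin{equation}\label{L}
Lu=\Delta u+2A\dz u+2B\db u+Qu,\qquad A,B\in L^2(\Omega),\quad Q\in L^s(\Omega).
\end{equation}
The function $u$ takes values in $\mathbb C^N$, and $A,B,Q$ are complex $N\times N$ matrices. The partial Cauchy data of $L$ are
$$
\mathcal C(L)=\{(u,\partial_\nu u)|_{\G};\ u\in W^{2,s}(\Omega),\ Lu=0,\ u|_{\Gamma_0}=0\}.
$$
Zero may be a Dirichlet eigenvalue. If $A,B\in L^p$ with $p>2$, an $H^1$ solution with the boundary values of a $W^{2,s}$ function lies in $W^{2,s}$. In that case, equality of the data formed with $H^1$ solutions implies equality of the sets above.

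Our question is: {\it which operators (\ref{L}) have the same set $\mathcal C(L)$?}

We call $L_1$ and $L_2$ {\it gauge equivalent} if there is a matrix $g\in W^{2,s}_{loc}(\Omega\cup\G)$, invertible at every point, such that $g=I$ and $\partial_\nu g=0$ on $\G$, and $L_2(gu)=gL_1u$ for all $u$. The last condition means that, in $\Omega$,
\begin{gather}
2\db g+A_2g=gA_1,\qquad 2\dz g+B_2g=gB_1,\label{g1}\\
\Delta g+2A_2\dz g+2B_2\db g+Q_2g=gQ_1.\label{g2}
\end{gather}

\begin{theorem}\label{T1}
Let $L_1,L_2$ be of the form (\ref{L}). Then $\mathcal C(L_1)=\mathcal C(L_2)$ if and only if $L_1$ and $L_2$ are gauge equivalent.
\end{theorem}

Neither the domain nor the principal part has to be known. Let $(M_j,\mathfrak m_j)$, $j=1,2$, be smooth compact connected orientable Riemannian surfaces whose boundaries share a nonempty open set $\G$. Let $L_j$ be the Laplace--Beltrami operator plus matrix terms of first and zero order, with coefficients in $L^2$ and $L^s$ respectively. In $\mathcal C(L_j)$ we now record the flux $\partial_\nu u\,d\sigma$ instead of $\partial_\nu u$.

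\begin{theorem}\label{T2}
If $\mathcal C(L_1)=\mathcal C(L_2)$, there is a diffeomorphism $\kappa:M_1\to M_2$ with $\kappa|_{\G}=\mathrm{id}$ and $\kappa^*\mathfrak m_2=c\,\mathfrak m_1$, $c>0$, such that $L_1$ and $c\,\kappa^*L_2$ are gauge equivalent.
\end{theorem}

For two plane domains which coincide near $\G$, the map $\kappa$ is the identity. Thus the inaccessible boundary, including all holes, is determined.

Imanuvilov and Yamamoto \cite{IY1} studied this problem for $A,B\in C^{5+\alpha}$ and $Q\in C^{4+\alpha}$. In \cite{IY2} they obtained gauge equivalence in the same class, on a known domain, when zero is not an eigenvalue. This is the closest earlier result. For data on the whole boundary of a known surface, Albin, Guillarmou, Tzou and Uhlmann \cite{AGTU} determined a connection and a matrix potential of positive Sobolev regularity.

For $N=1$, $A=B=0$ and full data, uniqueness is due to Bukhgeim \cite{Bu}. The range $s>1$ was reached recently by Feizmohammadi \cite{F} and by C\^arstea and Wang \cite{CW}. Conductivities with $\nabla\log\gamma\in L^2$ were recovered from full data in \cite{NRT}. For an arbitrary subboundary, potentials were determined in \cite{IUY,GT}, and the lowest regularity known to us is $W^{1,p}$, $p>2$ \cite{IY3}. Scalar operators with regular first-order terms are treated in \cite{IUY2,Tz}. An unknown surface was recovered in \cite{LU} without lower-order terms, and in \cite{CLT} from full data with a smooth scalar potential. As far as we know, Theorem \ref{T1} is new even for $N=1$, $A=B=0$, and for systems it is new even with full data.

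The proof does not use stationary phase. We attach a cap, continue a Green kernel of one operator as a solution for the other, and enlarge the region of agreement at a touching disc. This scheme is that of the preprint \cite{OAI} on smooth metrics in dimensions at least three, with antecedents in \cite{LU,DKSU}. Our local step is different. It is a telescoping series built from doubly exponential weights which stay bounded away from a small disc, so that distant coefficients, topology and boundary conditions play no role. Functions which are large only in a narrow region were used as probes by Ikehata \cite{Ik}. Working with a first-order system for the gradient goes back to \cite{BU}, and recovering a surface from an algebra of functions to Belishev \cite{Be}.

\begin{corollary}
Let $L_1,L_2$ be of the form (\ref{L}) with $\mathcal C(L_1)=\mathcal C(L_2)$. If one of the equalities $A_1=A_2$, $B_1=B_2$, $Q_1=Q_2$ holds, then all three hold.
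\end{corollary}

{\bf Proof.} Extend $F=g-I$ by zero across $\G$. We show that $F=0$.

{\bf Case 1: $A_1=A_2$ or $B_1=B_2$.} By (\ref{g1}), either $2\db F=FA_1-A_1F$ or $2\dz F=FB_1-B_1F$. Apply Proposition \ref{P1} below to $F$ or $\overline F$.

{\bf Case 2: $Q_1=Q_2$.} By (\ref{g2}), $F$ solves an $N^2$-system of the form (\ref{L}). Apply Proposition \ref{P2}. $\blacksquare$

{\bf Remark 1.} The identities stated in Theorem 1 of the arXiv version of \cite{IY1} say that $Q-2\dz A-BA$ and $Q-2\db B-AB$ are determined. Since
$$L=(2\dz+B)(2\db+A)+Q-2\dz A-BA,$$
and similarly in the other order, a gauge conjugates these matrices by $g$. So Theorem \ref{T1} gives those identities for $N=1$, and their conjugated form for $N\ge2$. The conjugation is needed: take $L_1=\Delta+Q_1$ and a smooth $g$ which equals $I$ near $\partial\Omega$ and does not commute with $Q_1$.

{\bf Remark 2.} The exponents cannot be lowered, even for $N=1$ and $\G=\partial\Omega$. In both examples below the Dirichlet problem itself degenerates. Let $\{z_n\}$ be dense in $\Omega$ and $l_n=\log(3\operatorname{diam}\Omega/|z-z_n|)$.

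(i) The function $\beta=\sum2^{-n}l_n^2$ lies in $W^{1,p}$ for all $p<2$, and $e^\beta$ is integrable on no disc. Take $A_j=-2j\db\beta$ and $B_j=Q_j=0$ for $j=1,2$. If $u\in W^{2,s}$ and $L_ju=0$, then $e^{-j\beta}\dz u$ is holomorphic. It must vanish, because $\dz u$ is integrable. Hence both operators have exactly the antiholomorphic solutions.

(ii) Take $s=1$, $A_j=B_j=0$ and $Q_j=j\sum2^{-n}|z-z_n|^{-2}l_n^{-2}\in L^1$. A solution $u\in W^{2,1}$ is continuous. If $u(z_n)=1$, then $-\Delta\re u\ge Q_j/2$ near $z_n$. This is impossible, since $\int Q_jl_n=\infty$. Hence zero is the only solution for both operators.

In both cases (\ref{g1}) would force $g=1$, although $L_1\ne L_2$.

\section{Preliminary results}

{\bf Notations.} We put $1/r=1/s-1/2$ and $t=4r$. The conjugate exponent of $q$ is $q'$, the $L^q$ norm is $\|\cdot\|_q$, and a subscript $c$ indicates compact support. The product $a\cdot b=\sum a_kb_k$ is bilinear, and $L^\top$ is the corresponding transpose. The disc with center $a$ and radius $\rho$ is $D(a,\rho)$, and $D_\rho=D(0,\rho)$. Locally, $W^{2,s}\subset W^{1,r}\subset C^0$, and $W^{2,s}$ is an algebra.

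Let $Tf=(\pi z)^{-1}*f$ and $\overline Tf=(\pi\overline z)^{-1}*f$. For $1<q<2$, the operator $T$ maps $L^q$ to $L^{2q/(2-q)}$, and $\nabla T$ is bounded on $L^q$. Also $T\db F=F$ if $F$ has compact support. Consequently
\begin{equation}\label{HLS}
\|HF\|_r\le C\|H\db F\|_s,\qquad F\in W^{1,s}_c,
\end{equation}
for every $H$ holomorphic near the support of $F$, with $C$ independent of $H$. For $q>2$ and $O'\Subset O$ we also have
\begin{equation}\label{Hol}
\|F\|_{C^{1-2/q}(O')}\le C(\|F\|_{L^q(O)}+\|\db F\|_{L^q(O)}).
\end{equation}
By conjugation, both estimates hold with $\dz$ in place of $\db$. Below, $O$ is a connected open set.

\begin{proposition}\label{P1}
Fix $V\in L^2_{loc}(O)$ and consider vector functions $F\in W^{1,s}_{loc}(O)$ with $|\db F|\le V|F|$.

{\bf A)} If a sequence of such functions is bounded in $L^r_{loc}(O)$ and tends to zero in $L^r$ on some disc, then it tends to zero in $L^r_{loc}(O)$. In particular, if $F$ vanishes on a disc, then $F=0$.

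{\bf B)} For each $a\in O$ there are $\rho,C>0$, independent of $F$, such that $\|F\|_{L^t(D(a,\rho))}\le C\|F\|_{L^r(D(a,3\rho))}$.
\end{proposition}

{\bf Proof.} Choose $\rho$ so that $V$ has small $L^2$ norm on $D(a,3\rho)\Subset O$.

A) Let $0<\rho_0<\rho$. Take a cutoff $\eta$ supported in $\rho_0/2<|z-a|<3\rho$ and equal to one for $\rho_0\le|z-a|\le2\rho$. Apply (\ref{HLS}) to $\eta F$ with $H=(z-a)^{-k}$, and absorb the term containing $V$ by H\"older's inequality. This gives
$$
\|F\|_{L^r(D(a,\rho))}\le C_k\|F\|_{L^r(D(a,\rho_0))}+C2^{-k}\|F\|_{L^r(D(a,3\rho))},
$$
with $C$ independent of $k$. Pass to the limit along the sequence, let $k\to\infty$, and use a chain of discs.

B) On $D(a,3\rho)$ write $\db F=\mathbf VF$, where the matrix $\mathbf V$ satisfies $|\mathbf V|\le V$ and is zero outside this disc. For a cutoff $\eta$ in this disc, $\eta F=T(\mathbf V\eta F)+T(F\db\eta)$. The last term is bounded in $L^r\cap L^\infty$ by $C\|F\|_{L^r(D(a,3\rho))}$. The operator $T\mathbf V$ is a contraction on both $L^r$ and $L^t$, so the Neumann series gives the claim. $\blacksquare$

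\begin{proposition}\label{P2}
Let $L$ have the form (\ref{L}) locally in $O$.

{\bf A)} Near each point there is an invertible matrix $E\in W^{2,s}$ with $LE=0$. For any such $E$, the operator $E^{-1}LE$ has the form (\ref{L}) with $Q=0$.

{\bf B)} A solution $u\in W^{2,s}_{loc}$ of $Lu=0$, or $v\in L^{s'}_{loc}$ of $L^\top v=0$, which vanishes on a disc vanishes in $O$.
\end{proposition}

{\bf Proof.} A) After dilating a small disc to $D_1$, the coefficients are small in $L^2$ and $L^s$. The solution with boundary value $I$ is then given by a Neumann series and is uniformly close to $I$. The new coefficients are $E^{-1}(AE+2\db E)$ and $E^{-1}(BE+2\dz E)$.

B) The assertion is local, so we may work in a disc with $Q=0$. For $u$, apply Proposition \ref{P1} to $(\dz u,\overline{\db u})$. The equation for $v$ reads
$$\dz(\db v-A^\top v)+\db(\dz v-B^\top v)=0.$$
Hence there is a distribution $p$ with $\db(v-p)=A^\top v$ and $\dz(v+p)=B^\top v$. We normalize it to vanish on a disc where $v=0$. The right-hand sides lie in $L^{r'}_{loc}$, so $v\pm p\in W^{1,r'}_{loc}$. Apply Proposition \ref{P1}, with $r'$ in place of $s$, to $(v-p,\overline{v+p})$. $\blacksquare$

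A {\it Green operator} for $L$ in $O$ is a linear map $G:L^s_c(O)\to W^{2,s}_{loc}(O)$, continuous on $L^s(J)$ for every compact $J$, such that
$$
LGf=f\quad(f\in L^s_c(O)),\qquad GLu=u\quad(u\in W^{2,s}_c(O)).
$$
No boundary condition is imposed. Two Green operators {\it agree in} $U$ if $G_1f=G_2f$ in $U$ for all $f\in L^s_c(U)$. In that case $L_1=L_2$ in $U$, as one sees by taking $f=L_1u$.

\begin{proposition}\label{P3}
If $U\subset O$ is open and nonempty and $x\ne x'$ lie in $O$, then the vectors $(Gf(x),Gf(x'))$, $f\in L^s_c(U)$, fill $\mathbb C^{2N}$.
\end{proposition}

{\bf Proof.} The functional $f\mapsto c\cdot Gf(x)+c'\cdot Gf(x')$ is represented by some $v\in L^{s'}_{loc}(O)$, and $L^\top v=c\delta_x+c'\delta_{x'}$. If $v=0$ in $U$, then $v=0$ by Proposition \ref{P2} in $O\setminus\{x,x'\}$. So $c=c'=0$. $\blacksquare$

\section{Proof of Theorem \ref{T1}}

Steps 1--3 establish the following local statement.

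\begin{proposition}\label{Ploc}
There are $\varepsilon_0,\delta>0$, depending only on $s$ and $N$, with the following property. Let $L_j=\Delta+P_j$, where $P_j=2A_j\dz+2B_j\db$ and $\|A_j\|_2+\|B_j\|_2\le\varepsilon_0$ in $D_{20}$. If $L_1,L_2$ have Green operators $G_1,G_2$ in $D_{20}$ which agree in $D_1$, then $L_1=L_2$ in $D_{1+\delta}$.
\end{proposition}

{\bf Step 1: Two estimates which are uniform in the phase.}

We use the annuli
$$
S=\{1<|z|<4\},\quad R=\{2<|z|<4\},\quad K=\{8<|z|<16\},\quad Z=\{1<|z|<20\},
$$
and the closed disc $\Sigma=\{|z|\ge1\}\cup\{\infty\}$ of the Riemann sphere. Fix smooth functions $\chi,\theta$ such that $\chi=1$ for $|z|\le8$, $\chi=0$ for $|z|\ge16$, $\theta=0$ for $|z|\le5/2$, and $\theta=1$ for $|z|\ge7/2$.

A {\it phase} is a function $\Phi=\varphi+i\psi$, holomorphic near $\Sigma$, with $|\Phi|\le1$ for $|z|\ge2$. We put
$$\|u\|_\Phi=\|e^{-\varphi}\nabla u\|_{L^r(S)}.$$
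The space $\mathcal X=G_1L^s_c(D_{20})$ contains $W^{2,s}_c(D_{20})$. For $u\in\mathcal X$ we have $u=G_1L_1u$ and $\theta u\in\mathcal X$. Let $\mathcal H$ consist of those $u\in\mathcal X$ with $L_1u=0$ in $Z$. For $u=G_1f\in\mathcal H$ put
$$w_u=G_2f-G_1f.$$
This function vanishes in $D_1$.

\begin{proposition}\label{Pw}
The following hold with $C$ independent of the phase $\Phi$.

{\bf A)} For $u\in\mathcal H$ we have $\|w_u\|_\Phi+\|e^{-\varphi}w_u\|_{L^\infty(S)}\le C\|u\|_\Phi$.

{\bf B)} For $f\in L^s(S)$, extended by zero, there is $u\in\mathcal X$, depending linearly on $f$, such that $L_1u=f$ in $Z$ and $\|u\|_\Phi\le C\|e^{-\varphi}f\|_{L^s(S)}$.
\end{proposition}

{\bf Proof.} We use a large integer $k$. Until it is fixed, $C$ is independent of $k$.

A) Let $u=G_1f$, $w=w_u$ and $u_j=G_jf$, and let $c_j$ be the mean of $u_j$ over $R$. Apply $G_jL_j$ to the compactly supported function $(1-\theta)(u_j-c_j)$. Since $L_j$ annihilates constants, we obtain
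$$u_j=(1-\theta)(u_j-c_j)+G_j[L_j,\theta](u_j-c_j).$$
By Poincar\'e's inequality,
\begin{equation}\label{far}
\|u_j\|_{W^{1,r}(4<|z|<16)}\le C\|\nabla u_j\|_{L^r(R)}.
\end{equation}
Put $H=z^{-k}e^{-\Phi}$. Apply (\ref{HLS}) to $\dz(\chi w)$, and its conjugate to $\db(\chi w)$. If $\varepsilon_0$ is small compared with the constant in (\ref{HLS}), we may absorb $P_2$ and get
$$
\|H\nabla(\chi w)\|_r\le C\|HL_2(\chi w)\|_s,\qquad L_2(\chi w)=\chi(P_1-P_2)u+[L_2,\chi]w.
$$
By (\ref{far}), the first term contributes at most $C\|u\|_\Phi$. The second is supported in $\overline K$, and contributes at most
$$
C8^{-k}\bigl(\|\nabla u\|_{L^r(R)}+\|\nabla w\|_{L^r(R)}\bigr)\le C\|u\|_\Phi+C2^{-k}\|H\nabla(\chi w)\|_r.
$$
Fix $k$ so that the last term is absorbed. Then $\|e^{-\varphi}\nabla(\chi w)\|_r\le C\|u\|_\Phi$. The uniform bound follows from $e^{-\Phi}\chi w=T(e^{-\Phi}\db(\chi w))$.

B) Now put $H=z^ke^{-\Phi}$. For $h\in L^s(Z)$, the form
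$$
\tfrac14H^{-1}T(Hh)\,dz+\tfrac14\overline H^{\,-1}\overline T(\overline Hh)\,d\overline z
$$
is closed in $|z|>1$ and is $O(|z|^{-k-1})$ at infinity. So it equals $dp$ for a function $p\in W^{2,s}(Z)$, which we take with mean zero over $K$. We have $\Delta p=h$ and $\|H\nabla p\|_{L^r(Z)}\le C\|Hh\|_s$. Put
$$e=[L_1,\chi]p,\qquad \mathcal Mh=[L_1,\theta]G_1e.$$
These functions are supported in $\overline K$ and $R$ respectively, and
$$
\|e\|_s\le C8^{-k}\|Hh\|_s,\qquad \|H\mathcal Mh\|_s\le C4^k\|e\|_s\le C2^{-k}\|Hh\|_s.
$$
Also $\|HP_1p\|_s\le\frac14\|Hh\|_s$ if $\varepsilon_0$ is small. Fix $k$ large. A Neumann series solves $h+P_1p-\mathcal Mh=f$ with $\|Hh\|_s\le2\|Hf\|_s$. Extend $p$ linearly to $W^{2,s}(D_{20})$ and set $u=\chi p-\theta G_1e\in\mathcal X$. In $Z$ we have
$$L_1u=(f+\mathcal Mh+e)-(e+\mathcal Mh)=f.$$
The estimate follows from the bounds for $\nabla p$ and $e$. $\blacksquare$

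{\bf Step 2: Continuation of the difference of the Green kernels.}

Let $\delta=1/(30r)$ and fix a point $y$ with $1<|y|<1+\delta$. After a rotation, $y>1$ is real. For $u\in\mathcal H$, let $\ell(u)$ be a fixed component of $w_u(y)$. Our aim is to show that $\ell=0$. From now on, constants may depend on $y$. By Proposition \ref{Pw},
\begin{equation}\label{l1}
|\ell(u)|\le Ce^{\varphi(y)}\|u\|_\Phi\quad\text{for every phase }\Phi.
\end{equation}

Let $\mathcal P$ be the convex set of functions $\Psi$, holomorphic near $\Sigma$, such that $\Psi(y)=1$ and $\re\Psi<0$ on $\{|z|\ge2\}\cup\{\infty\}$. Put
$$O_\Psi=D_1\cup\{1\le|z|<4;\ \re\Psi(z)<1\}.$$
This open set contains $D_1\cup R$, and it is connected. Indeed, by the minimum principle every component of $\Sigma\cap\{\re\Psi<1\}$ meets the unit circle. Moreover, removing the closed disc $\{|z|\ge4\}\cup\{\infty\}$ from a connected open set containing it leaves that set connected.

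Given $\Psi\in\mathcal P$, choose $m\ge\max_\Sigma\re\Psi$ and set
$$\tau_n=n^{1/m},\qquad \Phi_n=-\exp(\Psi\log\tau_n),\qquad n\ge1.$$
These are phases. Differentiation in $n$ gives $|\Phi_{n+1}-\Phi_n|\le\max_\Sigma|\Psi|$ on $\Sigma$, so consecutive weights are uniformly comparable. If $0<\epsilon\le1$ and $\re\Psi(x)\le1-\epsilon$, then
\begin{equation}\label{gap}
\varphi_n(y)-\varphi_n(x)\le-\tau_n+\tau_n^{1-\epsilon}\le2-\epsilon\tau_n/2.
\end{equation}

Let $f\in L^s_c(O_\Psi)$, and choose $\epsilon$ so that $\re\Psi\le1-\epsilon$ on $\Sigma\cap\operatorname{supp}f$. Let $u^n$ be given by Proposition \ref{Pw} B) for $f|_S$ and $\Phi_n$. Then $G_1f-u^n\in\mathcal H$. We define
\begin{equation}\label{series}
\langle v_\Psi,f\rangle=\lim_{n\to\infty}\ell(G_1f-u^n)=\ell(G_1f-u^1)+\sum_{n\ge1}\ell(u^n-u^{n+1}).
\end{equation}
By (\ref{l1}) and (\ref{gap}), the first term is at most $C\|f\|_s$, and the $n$-th term of the sum is at most $Ce^{-\epsilon\tau_n/2}\|f\|_s$. So (\ref{series}) defines a function $v_\Psi\in L^{s'}_{loc}(O_\Psi)$. It has two properties.

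(a) If $f\in L^s_c(D_1)$, then $\langle v_\Psi,f\rangle=\ell(G_1f)$, because all $u^n$ vanish.

(b) Let $u\in\mathcal X$ and $L_1u\in L^s_c(O_\Psi)$, and suppose that $\re\Psi<1$ on $\overline S\cap\operatorname{supp}\nabla u$. Then $\langle v_\Psi,L_1u\rangle=0$. Indeed, (\ref{l1}) and (\ref{gap}) give $|\ell(u-u^n)|\le Ce^{-\epsilon\tau_n/2}$ for some $\epsilon>0$.

In particular $L_1^\top v_\Psi=0$ in $O_\Psi$. By (a) and Proposition \ref{P2}, $v_\Psi$ does not depend on the choices made.

These functions fit together. Let $x\in O_\Psi\cap O_{\Psi'}$ and $\Psi_\lambda=(1-\lambda)\Psi+\lambda\Psi'$, $0\le\lambda\le1$. Then $x\in O_{\Psi_\lambda}$ for all $\lambda$. A path from $0$ to $x$ in $O_{\Psi_\lambda}$ has a connected neighborhood which lies in $O_{\Psi_\mu}$ for all $\mu$ near $\lambda$. By (a) and Proposition \ref{P2}, the germ of $v_{\Psi_\lambda}$ at $x$ is locally constant in $\lambda$. Hence $v_\Psi=v_{\Psi'}$ near $x$.

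Every $x\in D_4\setminus\{y\}$ lies in some $O_\Psi$: take
$$\Psi=-1+2(y/z)^n(z-x)/(y-x)$$
with $n$ large. We have thus obtained one function $v\in L^{s'}_{loc}(D_4\setminus\{y\})$ with $L_1^\top v=0$.

{\bf Step 3: Removal of the singularity.}

Put $\gamma=1-2/t=1-1/(2r)$. We first improve (\ref{l1}). If $\frac{d\Psi}{dz}(y)\ne0$, then
\begin{equation}\label{l2}
|\ell(u)|\le C\tau_n^{-\gamma}e^{\varphi_n(y)}\|u\|_{\Phi_n},\qquad u\in\mathcal H.
\end{equation}
To see this, apply Proposition \ref{P1} B) at $y$ to $e^{-\Phi_n}(\dz u_j,\overline{\db u_j})$, where $u_1=u$ and $u_2=u+w_u$. Together with Proposition \ref{Pw} A), it bounds $e^{-\varphi_n}\nabla w_u$ in $L^t$ near $y$ by $C\|u\|_{\Phi_n}$. By (\ref{Hol}), the functions
$$\omega_+=e^{-\Phi_n}w_u,\qquad \omega_-=e^{-\overline{\Phi}_n}w_u=e^{2i\psi_n}\omega_+$$
satisfy the same bound in $C^\gamma$ near $y$. Since $\Psi$ is invertible near $y$, for large $n$ there is a point $y_n$ with
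$$\Psi(y_n)=1+\frac{\log(1-i\pi/(2\tau_n))}{\log\tau_n},\qquad |y_n-y|\le C/\tau_n.$$
Then $\Phi_n(y_n)=\Phi_n(y)+i\pi/2$, and therefore
$$
2\omega_+(y)=\omega_+(y)-\omega_+(y_n)+e^{-2i\psi_n(y)}\bigl(\omega_-(y)-\omega_-(y_n)\bigr).
$$
This proves (\ref{l2}) for large $n$. The remaining $n$ are covered by (\ref{l1}).

Next we choose $\Psi$ so that $m$ is close to one. With $a=1/y$ and $\zeta=1/z$, put
$$
\Psi_*=1+4(\zeta-a)-4(1-a^2)\frac{\zeta-a}{1-a\zeta}.
$$
Its derivative vanishes at $y$. The fraction has modulus at most one on $\Sigma$. Hence $\re\Psi_*\le1+12\delta$ on $\Sigma$, and $\re\Psi_*\le-1+12\delta$ for $|z|\ge2$. For small $\mu>0$, the four functions
$$\Psi_*+\mu i^l(\zeta-a),\qquad l=0,1,2,3,$$
belong to $\mathcal P$, have nonzero derivative at $y$, and admit $m=1+1/(2r)$.

For small $\epsilon$, at each point of $J_\epsilon=\{\epsilon\le|z-y|\le2\epsilon\}$ one of the four has real part at most $1-c\epsilon$. We use (\ref{l2}) in (\ref{series}) on each of the four resulting parts of $J_\epsilon$, and find
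\begin{equation}\label{sing}
\|v\|_{L^{s'}(J_\epsilon)}\le C+C\sum_{n\ge1}n^{-\gamma/m}e^{-c\epsilon n^{1/m}/2}\le C\epsilon^{\gamma-m}=C\epsilon^{-1/r}.
\end{equation}

Now let $f\in L^s_c(D_1)$, $u=G_1f$ and $b=u(y)$. Take a standard cutoff $\eta_\epsilon$ which equals one on $D(y,\epsilon)$ and is supported in $D(y,2\epsilon)$. Write
$$
u^\epsilon:=u-\eta_\epsilon(u-b)=\theta u+(1-\theta)b+(1-\theta)(u^\epsilon-b).
$$
Property (b) applies to the first two terms on the right. The third has compact support in $D_4\setminus\{y\}$. Hence $\int v\cdot L_1u^\epsilon=0$, and by (a) this means that
$$\ell(u)=\int_{J_\epsilon}v\cdot[L_1,\eta_\epsilon](u-b).$$
By Proposition \ref{P1} B), $\nabla u\in L^t$ near $y$, so $|u-b|\le C\epsilon^{1-2/t}$ on $J_\epsilon$. H\"older's inequality gives
$$\|[L_1,\eta_\epsilon](u-b)\|_s\le C\epsilon^{2/r-2/t}=C\epsilon^{3/(2r)}.$$
With (\ref{sing}) we get $|\ell(u)|\le C\epsilon^{1/(2r)}$, so $\ell(u)=0$.

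Thus $G_1f=G_2f$ in $D_{1+\delta}$ for all $f\in L^s_c(D_1)$. With $P=P_1-P_2$, it follows that $PG_1f=0$ there for these $f$.

Let $J$ be a closed square in $\{1<|z|<1+\delta\}$ and let $h\in L^{s'}(J)$. The functional $f\mapsto\int_Jh\cdot PG_1f$ is represented by a function which is annihilated by $L_1^\top$ in $D_{20}\setminus J$ and vanishes in $D_1$. By Proposition \ref{P2} it vanishes outside $J$. So for every $f\in L^s_c(D_{20})$ we have $PG_1f=PG_1(1_Jf)$ on $J$, whence
$$
\|PG_1f\|_{L^s(J)}\le C\bigl(\|A_1-A_2\|_{L^2(J)}+\|B_1-B_2\|_{L^2(J)}\bigr)\|f\|_{L^s(J)},
$$
with $C$ independent of $J$. Subdivide a fixed square, sum the $s$-th powers, and let the mesh tend to zero. We obtain $PG_1f=0$ in that square. Taking $f=L_1u$ with $u\in C_c^\infty$ gives $P=0$ there. This proves Proposition \ref{Ploc}.

{\bf Step 4: Propagation of the gauge.}

\begin{proposition}\label{Pint}
Let $L_1,L_2$ have the form (\ref{L}) locally in $O$, with Green operators which agree in a nonempty connected open set $U\subset O$. Then $L_2g=gL_1$ for an invertible matrix $g\in W^{2,s}_{loc}(O)$ equal to $I$ in $U$.
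\end{proposition}

{\bf Proof.} Call a connected open set $W$, with $U\subset W\subset O$, {\it matched} if such a $g$ exists on $W$. The set $U$ is matched. For a matched set,
\begin{equation}\label{match}
G_2(gf)=gG_1f\quad\text{in }W,\qquad f\in L^s_c(W).
\end{equation}
For $f\in L^s_c(U)$ this follows from Proposition \ref{P2}. For fixed $x\in W$, each component of $f\mapsto(G_2gf-gG_1f)(x)$ annihilates $L_1W^{2,s}_c(W)$ and $L^s_c(U)$. So it vanishes, again by Proposition \ref{P2}, and (\ref{match}) follows.

By (\ref{match}) and Proposition \ref{P3}, the gauges of two matched sets coincide on their intersection. Hence there is a largest matched set $W$.

Suppose that $W\ne O$. Then some disc $D(a,\rho)\subset W$ has a boundary point $x\in O\setminus W$. By Proposition \ref{P3}, each $\det G_jf(x)$ is a nonzero polynomial in the matrix source $f\in L^s_c(U)$. Choose $f$ so that both matrices $E_j=G_jf$ are invertible at $x$. Near $x$ we have $L_jE_j=0$, and in $W$ we have $E_2=gE_1$.

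Near $x$, the operators $E_j^{-1}L_jE_j$ have no zero-order term, and $E_j^{-1}G_jE_j$ are Green operators for them. Shrink $D(a,\rho)$, keeping $x$ on its boundary, until these operators are defined in $D(a,20\rho)$ and their coefficients have small $L^2$ norm there. By (\ref{match}), the new Green operators agree in $D(a,\rho)$.

Dilations preserve the $L^2$ norm of first-order coefficients. So Proposition \ref{Ploc} gives $E_1^{-1}L_1E_1=E_2^{-1}L_2E_2$ in $D(a,(1+\delta)\rho)$. Then $E_2E_1^{-1}$ extends $g$ to this disc, which contains $x$. This contradicts the maximality of $W$. $\blacksquare$

{\bf Step 5: From Cauchy data to Green operators.}

Assume that $\mathcal C(L_1)=\mathcal C(L_2)$. Push the boundary slightly outward along an open arc $\Gamma'\Subset\G$. This gives a smooth domain $\widetilde\Omega=\Omega\cup\Gamma'\cup U$ with a connected cap $U$, in which we put $L_j=\Delta$. Let $\mathcal Y=W^{2,s}(\widetilde\Omega)\cap W_0^{1,s}(\widetilde\Omega)$.

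By hypothesis, every $u_1\in\mathcal Y$ with $L_1u_1=0$ in $\Omega$ has a {\it partner} $u_2\in\mathcal Y$, such that $L_2u_2=0$ in $\Omega$ and $u_2=u_1$ in $U$. The same holds with the indices exchanged.

Each $L_j:\mathcal Y\to L^s$ is a compact perturbation of $\Delta$, so it has index zero. Fix a disc $U_1\Subset U$. By Proposition \ref{P2}, restriction to $U_1$ is injective on the kernel of $L_1$ and on the annihilator of its range. Choose $\alpha_k,\beta_k\in C_c^\infty(U_1)$ dual to bases of these two spaces, and put
$$\mathcal Ku=\sum_k\beta_k\int\alpha_k\cdot u.$$
Then $L_1+\mathcal K$ is injective, and hence invertible. If $(L_2+\mathcal K)u_2=0$, then the partner of $u_2$ is zero. So $u_2=0$ in $U$, and $u_2=0$ by Proposition \ref{P2}. Thus $L_2+\mathcal K$ is invertible as well.

The two inverses restrict to Green operators in $\widetilde\Omega\setminus\overline U_1$. Taking partners shows that they agree in $U\setminus\overline U_1$. Proposition \ref{Pint} gives $g$, with $g=I$ and $\partial_\nu g=0$ on $\Gamma'$.

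If two solutions $u_1,u_2$ in $\Omega$ have the same Cauchy data, then $u_2-gu_1$ extends by zero across $\Gamma'$ as a solution. Hence $u_2=gu_1$. By Proposition \ref{P3}, this relation determines $g$ in $\Omega$. So $g$ does not depend on $\Gamma'$, and it has the required properties along all of $\G$.

{\bf Step 6: The converse.}

Let $g$ be a gauge, and let $u\in W^{2,s}(\Omega)$ satisfy $L_1u=0$ and $u|_{\Gamma_0}=0$. By symmetry, it suffices to show that $w=(g-I)u$ lies in $W^{2,s}(\Omega)\cap W^{1,s}_0(\Omega)$. This is clear if $\Gamma_0$ is empty. Otherwise put $d=\operatorname{dist}(\cdot,\Gamma_0)$, fix $q\in(2,r)$, and let $1/s_1=1/q+1/2$.

By (\ref{g1}), $\log|g|\in H^1(\Omega)$. Trudinger's inequality then shows that $g\in L^p(\Omega)$ for all finite $p$. Extend $u$ to $W^{1,r}(\mathbb R^2)$. By Morrey's inequality, $|u/d|^q$ is bounded by a constant times the maximal function of $|\nabla u|^q$. Hence $u/d\in L^r(\Omega)$ and $w/d\in L^q(\Omega)$.

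Extend $w$, the coefficients, and $f=(L_1-L_2)u\in L^s(\Omega)$ by zero. Then $w\in W^{2,s}_{loc}$ and $L_2w=f$ in $\mathbb R^2\setminus\Gamma_0$. On the discs $D$ of a Whitney covering of this set, the rescaled interior estimate reads
$$\|\nabla w\|_{L^q(D)}\le C\bigl(\|w/d\|_{L^q(2D)}+\|f\|_{L^{s_1}(2D)}\bigr).$$
The constant is uniform, because the rescaled coefficients are small on small discs. Summing the $q$-th powers gives $\nabla w\in L^q(\Omega)$. Since $w/d\in L^q$, cutting off near $\Gamma_0$ shows that $w\in W_0^{1,q}(\Omega)$. Then $\Delta w\in L^{s_1}$, so $w\in W^{2,s_1}(\Omega)$.

The Dirichlet problem for $L_2$ has index zero for both exponents $s_1<s$. When $s$ is replaced by $s_1$, the kernel can only grow and the annihilator of the range can only shrink. So neither changes, and $f\in L^s$ implies $w\in W^{2,s}(\Omega)$. Theorem \ref{T1} is proved. $\blacksquare$

\section{Proof of Theorem \ref{T2}}

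In a holomorphic coordinate, $L_j$ is a smooth positive multiple of an operator (\ref{L}). Hence Steps 4 and 5 above apply unchanged on a fixed surface. It remains to identify the surfaces.

{\bf Step 1: A common cap and the doubles.}

Near a point of $\G$, take conformal charts $z_1,z_2$ of $M_1,M_2$ onto upper half-discs, with $z_1=h(z_2)$ on $\G$ and $h'>0$. Extend $h$ so that $\db h$ vanishes to infinite order on the real axis, and use $h\circ z_2$ as a chart of $M_2$. In the charts $z_1$ and $h\circ z_2$, both conformal structures are Euclidean to infinite order along $\G$, and the flux is $-\partial_{x_2}u\,dx_1$.

We can therefore attach the same Euclidean cap $U$ along an arc $\Gamma'$, and put $L_j=\Delta$ in it. This gives smooth bordered Riemann surfaces $\widetilde M_j$, on which solutions have partners as before. Let $X_j$ be the closed double of $\widetilde M_j$, with anticonformal involution $\sigma$. We extend $L_j$ by reflection. Solutions which vanish on $\partial\widetilde M_j$ extend as odd solutions.

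For distinct $a,b\in U$, let $\varphi_j$ be a real $\sigma$-invariant solution on $X_j$ of
$$\Delta\varphi_j=2\pi(\delta_b+\delta_{\sigma b}-\delta_a-\delta_{\sigma a}).$$

{\bf Step 2: The function $\varphi_1-\varphi_2$ is constant in $U$.}

Let $n_0$ be the codimension of the range of the Dirichlet problem for $L_1$ on $\widetilde M_1$. The harmonic polar parts at $a$, spanned by the powers $-1,\dots,-n-n_0$ of $z-a$ and of its conjugate, form a space of dimension $2N(n+n_0)$. Subject to $n_0$ linear conditions, such a polar part belongs to a solution on $\widetilde M_1\setminus\{a\}$ with zero boundary values. Vanishing to order $n$ at $b$ imposes $N(2n-1)$ further conditions. So for each $n\ge1$ there is a nonzero solution $u^n$ with
$$u^n=O(|z-a|^{-n-n_0})\ \text{ at }a,\qquad u^n=O(|z-b|^n)\ \text{ at }b.$$
Its partner on $\widetilde M_2$ coincides with it in $U\setminus\{a\}$.

We work on either double, omit $j$, and put
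$$m_n(O)=\|e^{-n\varphi}u^n\|_{L^\infty(O)}+\|e^{-n\varphi}\nabla u^n\|_{L^r(O)}.$$
Let $Y_\rho$ be the complement of the closed discs of small radius $\rho$ about $a,b,\sigma a,\sigma b$. We claim that, uniformly in $n$,
\begin{equation}\label{dbl}
m_n(Y_{\rho/2})\le Cm_n(Y_\rho),\qquad m_n(Y_\rho)\le C_Dm_n(D)\quad\text{for each disc }D\subset Y_\rho.
\end{equation}

Take a coordinate $z$ centered at one of the four points, and a holomorphic function $H$ in the punctured disc with $|H|=|z|^{n_0+2}e^{-n\varphi}$. Then $H\dz u^n$ and $H\overline{\db u^n}$ extend holomorphically to the center. The function $Hu^n$ is continuous there, and $\db(Hu^n)=H\db u^n$. The maximum principle and the Cauchy--Pompeiu formula bound all three functions in $|z|<2\rho$ by $Cm_n(\{\rho<|z|<3\rho\})$. This gives the first inequality.

Suppose that the second inequality fails. Normalize so that $m_n(Y_\rho)=1$ and $m_n(D)\to0$ along a subsequence. On a small coordinate disc $O\subset Y_{\rho/2}$, take $E$ from Proposition \ref{P2} and a holomorphic $\Phi$ with $\re\Phi=\varphi$. Put
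$$\widetilde u=E^{-1}u^n,\qquad F_n=e^{-n\Phi}\bigl(\widetilde u,\ \dz\widetilde u,\ \overline{\db\widetilde u}\bigr).$$
Then $|\db F_n|\le V|F_n|$, with $V\in L^2$ independent of $n$. For $O''\Subset O'\subset O$, the estimate (\ref{Hol}) gives
$$m_n(O'')\le C\|F_n\|_{L^r(O')}\le Cm_n(O').$$
So the $F_n$ are bounded in $L^r$, by the first inequality in (\ref{dbl}). Proposition \ref{P1} A), applied along chains of such discs, gives $m_n(Y_\rho)\to0$. This contradiction proves (\ref{dbl}).

Let $D,D'\Subset U\setminus\{a,b\}$ be discs. By (\ref{dbl}), the ratio $m_n(D)/m_n(D')$ stays between two positive constants, on each of the two surfaces. The function $u^n$ in $U$ is the same for both. Letting $n\to\infty$, we get
$$\min_{\overline{D'}}(\varphi_2-\varphi_1)\le\max_{\overline D}(\varphi_2-\varphi_1).$$
Since the discs are arbitrary, $\varphi_2-\varphi_1$ is constant in $U$.

{\bf Step 3: Construction of $\kappa$.}

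By Step 2, the meromorphic forms $\omega_j^{a,b}=\dz\varphi_j\,dz$ on $X_j$ agree in $U$. Fix one pair $a_0,b_0$. Let $\mathcal F_j$ be the field generated over $\mathbb C$ by all quotients $\omega_j^{a,b}/\omega_j^{a_0,b_0}$. It contains nonconstant functions, so it is the pullback of the function field of a closed Riemann surface under a branched covering $\pi$.

Choose $a\in U$ such that $\pi(a)$ is a regular value, its fiber contains no zero or pole of $\omega_j^{a_0,b_0}$, and $\pi(\sigma a)\ne\pi(a)$. The last condition can be met because $\pi\circ\sigma$ is antiholomorphic. Choose $b$ so that $b$ and $\sigma b$ are outside this fiber. The corresponding quotient has a pole at $a$ and at no other point of the fiber. Hence $\pi$ has degree one, and $\mathcal F_j$ is the whole function field of $X_j$.

Restriction to $U$ identifies $\mathcal F_1$ with $\mathcal F_2$. This isomorphism is induced by a biholomorphism $\kappa:X_1\to X_2$. It is the identity in $U$, since meromorphic functions separate points. Therefore $\kappa^*\omega_2^{a,b}=\omega_1^{a,b}$. Comparing residues gives $\kappa(\sigma a)=\sigma a$ for all $a\in U$, so $\kappa\sigma=\sigma\kappa$. Thus $\kappa$ maps $\widetilde M_1$ onto $\widetilde M_2$, maps $M_1$ onto $M_2$, and fixes $\Gamma'$.

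After identifying the surfaces by $\kappa$, Step 5 of Section 3 gives a gauge $g$, normalized on $\Gamma'$. It satisfies $u_2\circ\kappa=gu_1$ for all solutions with the same Cauchy data. If another arc of $\G$ yields $\kappa'$ and $g'$, then
$$g(x)^{-1}u_2(\kappa x)=g'(x)^{-1}u_2(\kappa'x)$$
for all such $u_2$ and all interior points $x$. By Proposition \ref{P3}, $\kappa=\kappa'$ and $g=g'$. Hence $\kappa$ and $g$ have the required properties on all of $\G$. $\blacksquare$

\end{document}
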